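\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\begin{center}
{\LARGE First-Order Transitions in Disordered Long-Range Models\\[2mm] without Symmetry between the Phases}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that first-order phase transitions of lattice models on $\Z^d$ with an attraction $|x-y|^{-\alpha}$ survive weak quenched disorder when $d<\alpha<\min\{d+1,3d/2\}$. The coexisting phases need not be related by a symmetry, the temperature need not be low, and the disorder needs only a second moment. This is a converse to the Aizenman--Wehr rounding theorem. The range of exponents is optimal for $d=1$ and misses only $\alpha=3$ for $d=2$. As applications, we show that the long-range Potts model with many colors keeps its latent heat under random bonds, as conjectured for the chain by Angl\`es d'Auriac and Igl\'oi, and we treat Ising models in asymmetric random fields and quantum spin systems.
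\end{abstract}

\section{Introduction}

Whether a first-order transition can withstand a small amount of frozen randomness is one of the basic questions about disordered systems. The heuristic of Imry and Ma \cite{IM}, extended to thermally driven transitions by Imry and Wortis \cite{IW}, compares the cost of a droplet of side $L$ with the fluctuation $L^{d/2}$ of its free energy. For an attraction $|x-y|^{-\alpha}$ with $d<\alpha<d+1$ the cost is $L^{2d-\alpha}$, so the transition should survive when $\alpha<3d/2$. One half of this picture is a general theorem. Aizenman and Wehr \cite{AW} proved that, for $d\le2$, disorder makes the density conjugate to it continuous if $\alpha>3d/2$, and also if $d=1$ and $\alpha=3/2$. A quantum version is in \cite{AGL}.

The other half has been established for particular models. Order in the nearest-neighbor random field Ising model in $d\ge3$ is due to Bricmont and Kupiainen \cite{BK}. Ding and Zhuang \cite{DZ} found a short proof, which also covers Potts spins, and Ding, Liu and Xia \cite{DLX} reached all subcritical temperatures. Long-range Ising models were treated in \cite{COP,ABM}. The work closest to ours is that of Ding, Huang and Maia \cite{DHM}, who proved order at low temperature in a weak Gaussian field for $d=1$, $1<\alpha<3/2$, and for $d=2$, $2<\alpha\le3$.

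In all these works the phases are exchanged by a symmetry that preserves the law of the disorder. The symmetry locates the transition in advance and centers the bulk free energy of a droplet. It is absent at a transition with latent heat, and it is lost in the Ising model as soon as the fields have an asymmetric law. A random version of Pirogov--Sinai theory, announced by Zahradn\'ik, is described in \cite[Appendix B.4.4]{EFS}. It concerns short-range models at low temperature in $d\ge3$. For $d\le2$ we know of no converse to \cite{AW} that does without symmetry.

Here we prove such a converse. The spins take values in a set $\Omega_0$ with $q$ elements. We fix $\phi:\Omega_0\to\R^n$ with $|\phi|\le1$, write $u_x=\phi(\sigma_x)$, and consider the Hamiltonian
\begin{equation}\label{ham}
H_\Lambda=-\sum_{\{x,y\}\subset\Lambda}J_{xy}\,u_x\cdot u_y+\sum_{X\subset\Lambda}(\Phi_X+\Psi_X),\qquad J_{xy}=\frac{\ind_{x\neq y}}{|x-y|^{\alpha}} .
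\end{equation}
The distance is either Euclidean or $\ell^1$. We always assume
\begin{equation}\label{range}
d<\alpha<\min\{d+1,\,3d/2\}.
\end{equation}
The potential $\Phi$ is deterministic, of any size and sign, and decays faster than $J$. The disorder $\Psi$ consists of independent centered terms and has strength $\eps$. Both $\Phi$ and the law of $\Psi$ are invariant under lattice translations and reflections; see Definition \ref{def:model}.

Let $p_\Psi(\beta,h)$ be the quenched pressure in a field $h\in\R^n$ conjugate to $u$. As in \cite{AW}, a first-order transition is a point where $p_\Psi$ is not differentiable. The \emph{pure phases} are the ergodic Gibbs measures of the clean model, $\Psi=0$, at $h=0$.

\begin{theorem}\label{thm:main}
Suppose that at $\beta_0>0$ the clean model has finitely many pure phases, with distinct magnetizations $m_1,\dots,m_r$, $r\ge2$, and with energy densities $e_1,\dots,e_r$. For every $\eta>0$ there is $\eps_0>0$ such that the following holds for every disorder of strength $\eps\le\eps_0$.
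\begin{enumerate}
\item[(a)] There is $h_t$, with $|h_t|\le\beta_0\eps$, at which $p_\Psi(\beta_0,\cdot)$ is not differentiable. If the $m_i$ are affinely independent, the subdifferential at $h_t$ has an extreme point within $\eta$ of each $m_i$.
\item[(b)] If $e_i<e_j$ are consecutive values of the energy, there is $\beta_t$, with $|\beta_t-\beta_0|\le\eta$, at which $\partial_\beta p_\Psi(\beta,0)$ jumps by at least $e_j-e_i-\eta$.
\end{enumerate}
\end{theorem}

By \cite{AW}, part (a) fails for the Ising model in a Gaussian field when $d=1$, $3/2\le\alpha\le2$, and when $d=2$, $\alpha>3$. So \eqref{range} is optimal for $d=1$, and for $d=2$ only $\alpha=3$ is left undecided.

\medskip
\underline{\textit{Random bonds.}} The standard example of a transition with latent heat is the Potts model with many colors \cite{KS}. For clean long-range models the transition was proved to be of first order in \cite{BCC} when the interaction is sufficiently spread out. Consider
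\begin{equation}\label{potts}
H_\Lambda=-\sum_{\{x,y\}\subset\Lambda}(J_{xy}+\zeta_{xy})\ind_{\sigma_x=\sigma_y},
\end{equation}
with independent centered $\zeta_{xy}$. Angl\`es d'Auriac and Igl\'oi \cite{AI} studied the chain with random nearest-neighbor bonds in the limit $q\to\infty$. From a droplet argument and numerics they concluded that the transition stays of first order at weak disorder for $\alpha<3/2$, and they conjectured the same for large finite $q$. We prove this. Put $\hat J=\sum_yJ_{0y}$, so that the clean energy density takes values in $[-\hat J/2,0]$.

\begin{theorem}\label{thm:potts}
For every $\eta>0$ there is $q_0$ with the following property. If $q\ge q_0$ and the disorder in \eqref{potts} has strength $\eps\le\eps_0(q,\eta)$, then $\partial_\beta p_\Psi(\beta,0)$ jumps by at least $\hat J/2-\eta$ at some $\beta_t\in[\hat J^{-1}\log q,\,4\hat J^{-1}\log q]$.
\end{theorem}

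\underline{\textit{Random fields.}} For Ising spins $u_x=\sigma_x=\pm1$, let
\begin{equation}\label{ising}
H_\Lambda=-\sum_{\{x,y\}\subset\Lambda}(J_{xy}+\zeta_{xy})\sigma_x\sigma_y-\sum_{x\in\Lambda}\zeta_x\sigma_x .
\end{equation}
Denote by $\beta_c$ and $m^*(\beta)$ the critical point and the spontaneous magnetization of the clean model.

\begin{corollary}\label{cor:ising}
Let $\beta>\beta_c$ and $\eta>0$. If the disorder in \eqref{ising} has small enough strength, there is $h_t$ at which $\partial_hp_\Psi(\beta,h)$ jumps from below $-m^*(\beta)+\eta$ to above $m^*(\beta)-\eta$. If the law of $\zeta_x$ is symmetric, then $h_t=0$.
\end{corollary}

In the range \eqref{range}, this extends \cite{DHM} to every subcritical temperature and to arbitrary centered fields of small variance. It also allows Gaussian couplings $\zeta_{xy}$ whose standard deviation is a small multiple of $|x-y|^{-b}$, for any $b>\alpha/2$. For $b\le d$ these are not absolutely summable.

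\medskip
\underline{\textit{Quantum spins.}} The components of $\phi$ and the potentials may also be non-commuting Hermitian matrices, as in \cite{AGL}.

\begin{theorem}\label{thm:quantum}
Theorem \ref{thm:main} holds for quantum spin systems, for all disorders that satisfy in addition $\sum_{X\ni0}\E\|\Psi_X\|\le1$.
\end{theorem}

Everything follows from one estimate, Proposition \ref{prop:IR}. It says that the magnetization of a block of side $L$ is polynomially close to that of the whole system, uniformly in the disorder. Weak disorder cannot change what is seen at a fixed scale, so it cannot create new values of the magnetization. A transition then follows from a forbidden gap, as in \cite{BC}.

The disordered model is not reflection positive. To prove the estimate we use only the reflection positivity of the kernel $J$, which goes back to \cite{FILS} and was applied to energies of profiles in \cite{GLL}. We couple a block to its own mirror images and show that this changes its pressure by much less than $L^{d-\alpha}$. The comparison uses a trial state whose blocks have independent disorder and are mirror images of each other in law. This spatial reflection takes the place of a symmetry between the phases.

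Section \ref{sec:pre} fixes the setting and collects elementary bounds on the disorder. The reflected kernels are studied in Section \ref{sec:ker}, and the main estimate is proved in Section \ref{sec:bounds}. Section \ref{sec:pt} proves Theorem \ref{thm:main}, and Section \ref{sec:app} proves the other three results. Section \ref{sec:end} lists what remains open.

\section{Preliminaries}\label{sec:pre}

Put $s=\alpha-d$, so that $0<s<\min\{1,d/2\}$, and fix $a\in(s,1]$. Constants $c,C$ depend only on $d,\alpha,a$. Diameters are taken in the sup norm, and $\Lambda_L=\{1,\dots,L\}^d$. Let $\mathbb G$ be the group generated by the translations of $\Z^d$ and the reflections $x_i\mapsto-x_i$.

\begin{definition}\label{def:model}
The \emph{potential} $\Phi$ is a $\mathbb G$-invariant family of functions $\Phi_X:\Omega_0^X\to\R$, indexed by the finite nonempty sets $X\subset\Z^d$, such that
\[
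\|\Phi\|:=\sum_{X\ni0}(1+\diam X)^a\|\Phi_X\|_\infty<\infty .
\]
A \emph{disorder} $\Psi$ is a family of independent centered random functions $\Psi_X:\Omega_0^X\to\R$ with $\mathbb G$-invariant law. Its \emph{strength} $\eps$ is given by
\[
\eps^2:=\sum_{X\ni0}(1+\diam X)^a\,\E\|\Psi_X\|_\infty^2<\infty .
\]
\end{definition}

For a deterministic function $f$ of the spins in $\Lambda$, set
\[
Z_\Lambda[f]=\sum_{\sigma\in\Omega_0^\Lambda}\exp\Big(-\beta H_\Lambda+h\cdot\sum_{x\in\Lambda}u_x+f\Big),\qquad P_L[f]=L^{-d}\,\E\log Z_{\Lambda_L}[f].
\]
We write $Z_\Lambda=Z_\Lambda[0]$ and use $\langle\cdot\rangle$ for thermal averages. The first lemma is the usual way of handling square-summable disorder; compare \cite{EH}.

\begin{lemma}\label{lem:remove}
Deleting the term $\Psi_X$ lowers $\E\log Z_\Lambda[f]$ by an amount between $0$ and $\frac12\beta^2\E\|\Psi_X\|_\infty^2$. Moreover, $|\E\langle\Psi_X\rangle|\le\beta\,\E\|\Psi_X\|_\infty^2$. Both statements remain true after other terms have been deleted.
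\end{lemma}

\begin{proof}
Let $F(t)$ be $\log Z_\Lambda[f]$ with $\Psi_X$ replaced by $t\Psi_X$. Then $0\le F''\le\beta^2\|\Psi_X\|_\infty^2$. Also $\E F'(0)=0$, because $\Psi_X$ is centered and independent of the other terms. Integrate in $t$ and use $F'(1)=-\beta\langle\Psi_X\rangle$.
\end{proof}

Tile $\Z^d$ by translates of $\Lambda_L$, and call a set \emph{cut} if it lies in no single tile. The proportion of translates of $X$ that are cut is at most $\min\{1,d\diam X/L\}\le d(\diam X/L)^a$. By Lemma \ref{lem:remove}, in a union of tiles, deleting all $\Phi_X$ and $\Psi_X$ with $X$ cut changes $\E\log Z[f]$ per site by at most
\begin{equation}\label{cut}
d\,(\beta\|\Phi\|+\beta^2\eps^2)L^{-a}.
\end{equation}
The cut couplings $J_{xy}$ contribute at most $C\beta L^{-s}$ per site. Comparing $P_L[0]$ and $P_{L'}[0]$ with $P_{LL'}[0]$, we see that $p_\Psi(\beta,h)=\lim_LP_L[0]$ exists, and that the convergence is uniform in $h$. The limit is convex in $(\beta,h)$. If $p_0$ is the clean pressure, Lemma \ref{lem:remove} gives
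\begin{equation}\label{close}
0\le p_\Psi-p_0\le\beta^2\eps^2/2 .
\end{equation}

\begin{definition}
A \emph{quenched state} at $(\beta,h)$ is a weak limit point, as $N\to\infty$, of the Gibbs measure in $\Lambda_N$ averaged over the disorder and over the position of the origin in $\Lambda_N$.
\end{definition}

Quenched states are translation-invariant measures on $\Omega_0^{\Z^d}$. For any such measure $\mu$ we set
\[
m(\mu)=\mu(u_0),\qquad e(\mu)=-\frac12\sum_yJ_{0y}\,\mu(u_0\cdot u_y)+\sum_{X\ni0}\frac{\mu(\Phi_X)}{|X|}.
\]
We also put $M_L=L^{-d}\sum_{x\in\Lambda_L}u_x$ and let $M_\infty$ be its limit in $L^2(\mu)$.

\begin{lemma}\label{lem:decouple}
Let $\mu$ be a quenched state, $B=\Lambda_L$, and $f$ a function of the spins in $B$. Then
\[
L^{-d}\Big(\mu(f)-\frac\beta2\sum_{x\in B,\,z\notin B}J_{xz}\,\mu(u_x\cdot u_z)\Big)\le P_L[f]-p_\Psi+d(\beta\|\Phi\|+\beta^2\eps^2)L^{-a}.
\]
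\end{lemma}

\begin{proof}
Choose one of the $L^d$ tilings by translates of $B$, and keep the tiles contained in $\Lambda_N$. They cover all but $o(N^d)$ sites. In the exponent of $Z_{\Lambda_N}$, delete the couplings $J_{xz}$ that do not lie in one of these tiles, and add a translate of $f$ in each tile. Call the result $\tilde Z$.

By Jensen's inequality, $\E\log\tilde Z-\E\log Z_{\Lambda_N}$ is at least the mean of the change in the exponent. After averaging over the tilings and dividing by $N^d$, this mean tends to the left-hand side along the subsequence defining $\mu$. On the other hand, $\tilde Z$ factorizes once the cut terms of $\Phi$ and $\Psi$ are deleted. So $N^{-d}\E\log\tilde Z$ is at most $P_L[f]$ plus \eqref{cut} plus $o(1)$.
\end{proof}

The next lemma uses a self-normalized martingale bound in the style of \cite{De}. It is the reason why second moments suffice.

\begin{lemma}\label{lem:max}
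For any finite family $(f_w)_{w\in W}$ of deterministic functions,
\[
\E\log\sum_{w\in W}Z_B[f_w]\le\max_w\E\log Z_B[f_w]+\log|W|+4\beta\eps\sqrt{|B|\log|W|}.
\]
\end{lemma}

\begin{proof}
Let $F_w=\log Z_B[f_w]$, and reveal the $\Psi_X$, $X\subset B$, one at a time. The martingale increment $D_X$ of $F_w$ satisfies
\[
|D_X|\le b_X:=\beta(\|\Psi_X\|_\infty+\E\|\Psi_X\|_\infty).
\]
This bound does not depend on $w$ and is independent of the past. Since $e^{x-x^2/2}\le1+x+x^2/2$ for all real $x$, the conditional mean of $e^{\lambda D_X-\lambda^2b_X^2/2}$ is at most $e^{\lambda^2\E b_X^2/2}$. With $V=\sum_Xb_X^2$, this gives
\[
\E\,e^{\lambda(F_w-\E F_w)-\lambda^2V/2}\le e^{\lambda^2\E V/2}.
\]
Summing over $w$ and applying Jensen's inequality, we get $\lambda\,\E\max_w(F_w-\E F_w)\le\log|W|+\lambda^2\E V$. Use $\E V\le4\beta^2\eps^2|B|$ and optimize over $\lambda>0$.
\end{proof}

We recall three standard facts. The first two are in \cite[Chapters 14--16]{Ge} and \cite{Is}, and the third is \cite[Theorems 25.5 and 25.6]{Ro}. Let $\mathcal S(\mu)$ be the entropy density, and let $p_0(\beta,h;f)$ be the clean pressure with all translates of a local function $f$ added to the exponent.
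\begin{itemize}
\item[(F1)] A translation-invariant $\mu$ is a Gibbs measure of the clean model at $(\beta,0)$ if and only if it maximizes $\mathcal S-\beta e$, the maximum being $p_0(\beta,0)$. Equivalently, $\mu(f)\le p_0(\beta,0;f)-p_0(\beta,0)$ for every local $f$. We call such a $\mu$ an \emph{equilibrium state}.
\item[(F2)] Almost all ergodic components of an equilibrium state $\mu$ are pure phases, and $(-e(\mu),m(\mu))$ is a subgradient of $p_0$ at $(\beta,0)$.
\item[(F3)] A finite convex function on an open convex set is differentiable on a dense subset. Every extreme point of its subdifferential at a point is a limit of gradients at points converging to it.
\end{itemize}

\section{Reflected Kernels}\label{sec:ker}

Let $R\subset\Z^d$ be a box. The reflections in its faces, placed at half-integer coordinates, generate a subgroup of $\mathbb G$ with fundamental domain $R$. Let $\Pi_R:\Z^d\to R$ be the corresponding folding map.

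\begin{definition}
The \emph{reflected kernel} of $R$ is
\[
J^R_{xy}=\sum_{z:\,\Pi_Rz=y}J_{xz},\qquad x,y\in R .
\]
For the cube $B=\Lambda_L$ we write $\Pi=\Pi_B$ and $K^L_{xy}=J^B_{xy}-J_{xy}$.
\end{definition}

The matrix $J^R$ is symmetric and its row sums equal $\hat J$. The kernel $K^L$ has nonnegative entries and couples $B$ to its mirror images. We shall compare the forms
\[
\mathcal E(v)=\frac12\sum_{x,y\in\Z^d}J_{xy}|v_x-v_y|^2,\qquad
\mathcal E_R(v)=\frac12\sum_{x,y\in R}J^R_{xy}|v_x-v_y|^2=\hat J\sum_{x\in R}|v_x|^2-\langle v,J^Rv\rangle .
\]
The following is the reflection positivity of power laws \cite{FILS}, in the form we need.

\begin{lemma}\label{lem:rp}
For every $\kappa\in\R^{d-1}$ there is a positive measure $\rho_\kappa$ on $(0,1)$ such that, for all integers $j\ne0$,
\[
\tilde J(j,\kappa):=\sum_{z\in\Z^{d-1}}|(j,z)|^{-\alpha}e^{i\kappa\cdot z}=\int\lambda^{|j|}\,\rho_\kappa(d\lambda).
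\]
\end{lemma}

\begin{proof}
For the $\ell^1$ norm, write $|x|^{-\alpha}=\Gamma(\alpha)^{-1}\int_0^\infty t^{\alpha-1}e^{-t|x|}dt$ and use
\[
\sum_{z\in\Z}e^{-t|z|+i\kappa z}=\frac{\sinh t}{\cosh t-\cos\kappa}>0 .
\]
This also covers $d=1$. For the Euclidean norm, apply Poisson summation to the classical Bessel formula
\[
\int_{\R^{d-1}}(j^2+|z|^2)^{-\alpha/2}e^{i\kappa\cdot z}dz=c\int_{|\kappa|}^\infty e^{-|j|t}(t^2-|\kappa|^2)^{s/2}\,dt .
\]
In both cases $\lambda=e^{-t}$.
\end{proof}

\begin{proposition}[Neumann bracketing]\label{prop:bracket}
For every finitely supported $v$, we have $\mathcal E(v)\ge\sum_{B'}\mathcal E_{B'}(v)$, where $B'$ runs over the tiles $\Lambda_L+Lz$, $z\in\Z^d$.
\end{proposition}

\begin{proof}
It suffices to consider real $v$. We first show that $\mathcal E_R\ge\mathcal E_{R^+}+\mathcal E_{R^-}$ when a box $R$ is cut into two equal halves. Suppose that $x_1$ ranges over $\{1,\dots,l\}$ in $R^+$ and over $\{1-l,\dots,0\}$ in $R^-$. Let $\vartheta$ be the reflection $x_1\mapsto1-x_1$, and put $Q_{xy}=J^R_{x,\vartheta y}$ for $x,y\in R^+$. Then $J^{R^+}_{xy}=J^R_{xy}+Q_{xy}$, and symmetrically for $R^-$. Expanding the forms gives
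\[
\mathcal E_R(v)-\mathcal E_{R^+}(v)-\mathcal E_{R^-}(v)=\langle g,Qg\rangle,\qquad g=(v-v\circ\vartheta)|_{R^+}.
\]

To see that $Q\ge0$, use the Neumann cosine basis in the last $d-1$ coordinates. These cosines are invariant under folding, and $J$ is even in each coordinate, so $Q$ is block diagonal in this basis. The points that fold onto $1-y_1$ are $1-y_1+4l\Z$ and $2l+y_1+4l\Z$. Hence the block with frequency $\kappa$ has entries
\[
\sum_{j\in\Z}\big[\tilde J(x_1+y_1-1+4lj,\kappa)+\tilde J(x_1-y_1+2l+4lj,\kappa)\big].
\]
For $0<t<4l$ we have $\sum_j\lambda^{|t+4lj|}=(\lambda^t+\lambda^{4l-t})/(1-\lambda^{4l})$. By Lemma \ref{lem:rp}, the entries equal
\[
\int\frac{\chi_\lambda(x_1)\chi_\lambda(y_1)}{1-\lambda^{4l}}\,\rho_\kappa(d\lambda),\qquad \chi_\lambda(t)=\lambda^{t-1/2}+\lambda^{2l+1/2-t}.
\]
Each block is therefore positive semi-definite.

Now let $R=\{1-2^jL,\dots,2^jL\}^d$. Repeated halving gives $\mathcal E_R(v)\ge\sum_{B'\subset R}\mathcal E_{B'}(v)$. As $j\to\infty$, $J^R_{xy}\to J_{xy}$, and so $\mathcal E_R(v)\to\mathcal E(v)$.
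\end{proof}

Define
\begin{equation}\label{psi}
\psi_L(k)=L^{-d}\sum_{x\in B,\,z\notin B}J_{xz}\big[\cos k\cdot(x-\Pi z)-\cos k\cdot(x-z)\big].
\end{equation}

\begin{corollary}\label{cor:psi}
The matrix $K^L$ is positive semi-definite, and $\psi_L\ge0$. Moreover, there is $c_0>0$ such that $\psi_L(k)\ge c|k|^s$ for $|k|\le c_0/L$.
\end{corollary}

\begin{proof}
For $v$ supported in $B$, Proposition \ref{prop:bracket} reads $\langle v,K^Lv\rangle\ge0$.

Let $v^k_x=e^{ik\cdot x}$ and $\omega(k)=\sum_yJ_{0y}(1-\cos k\cdot y)$. Then $\psi_L(k)=\omega(k)-L^{-d}\mathcal E_B(v^k)$. Apply Proposition \ref{prop:bracket} to $v^k\ind_{\Lambda_N}$, with $N$ a multiple of $L$. Since $\mathcal E(v^k\ind_{\Lambda_N})=N^d\omega(k)+o(N^d)$, we obtain $\psi_L\ge0$.

Finally, $|x-\Pi z|\le\min\{|x-z|,dL\}$ for $x\in B$. Hence
\[
L^{-d}\mathcal E_B(v^k)\le C|k|^2\sum_yJ_{0y}\min\{|y|,L\}^2\le C|k|^2L^{2-s}.
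\]
For $|k|\le1$, the terms with $|y|\le1/|k|$ give $\omega(k)\ge c|k|^s$. The last claim follows for small $c_0$.
\end{proof}

\section{Free Energy Bounds}\label{sec:bounds}

Let $B=\Lambda_L$. For a positive semi-definite matrix $K$ on $B$, write $\|v\|_K^2=\sum_{x,y}K_{xy}\,v_x\cdot v_y$. For a profile $w\in(\R^n)^B$, put
\[
f_K=\frac\beta2\|u\|_K^2,\qquad f_{K,w}=f_K-\frac\beta2\|u-w\|_K^2=\beta\langle u,Kw\rangle-\frac\beta2\|w\|_K^2 .
\]
The first lemma replaces the attraction $f_K$ by a field that does not depend on the disorder. It is a form of the approximating Hamiltonian method \cite{Bo}, with the error controlled by Maurey's sampling argument \cite{Pi}.

\begin{lemma}\label{lem:linear}
Let $K$ be positive semi-definite with nonnegative entries. For any $B^\circ\subset B$ and $\varrho\in(0,1]$,
\[
P_L[f_K]\le\sup_wP_L[f_{K,w}]+\frac{\beta\Delta}{2L^d}+\varrho\log q+4\beta\eps\sqrt{\varrho\log q},
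\]
where
\[
\Delta=\sum_{x\in B\setminus B^\circ}\sum_{y\in B}K_{xy}+\frac1\varrho\sum_{x\in B^\circ}K_{xx}.
\]
\end{lemma}

\begin{proof}
Let $\xi_x$, $x\in B^\circ$, be independent Bernoulli variables of mean $\varrho$, independent of the disorder. Put $\xi_x=0$ elsewhere, and $\hat u_x=\xi_xu_x/\varrho$. For every spin configuration,
\[
\E_\xi\|u-\hat u\|_K^2=\|u\ind_{B\setminus B^\circ}\|_K^2+\frac{1-\varrho}{\varrho}\sum_{x\in B^\circ}K_{xx}|u_x|^2\le\Delta .
\]
Given $\xi$, the profile $\hat u$ ranges over a set $W_\xi$ with at most $q^{|\xi|}$ elements, where $|\xi|=\sum_x\xi_x$. By Jensen's inequality in the Gibbs measure of $Z_B[f_K]$,
\[
\log Z_B[f_K]-\frac\beta2\big\langle\|u-\hat u\|_K^2\big\rangle\le\log Z_B\Big[f_K-\frac\beta2\|u-\hat u\|_K^2\Big]\le\log\sum_{w\in W_\xi}Z_B[f_{K,w}].
\]
Average over the disorder using Lemma \ref{lem:max}. Then average over $\xi$, using $\E_\xi|\xi|\le\varrho L^d$ and the concavity of the square root.
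\end{proof}

The second lemma is the only place where the reflection invariance of $\Phi$ and of the law of $\Psi$ is used.

\begin{lemma}\label{lem:mirror}
For $K=K^L$ and every $w$, we have $P_L[f_{K,w}]\le p_\Psi+d\beta\|\Phi\|L^{-a}$.
\end{lemma}

\begin{proof}
Let $N$ be a multiple of $L$. In each tile $B'\subset\Lambda_N$, take the Gibbs measure of $Z_{B'}[f]$ with
\[
f=\beta\sum_{x\in B'}u_x\cdot(Kw)_{\Pi x}-\frac\beta2\|w\|_K^2 .
\]
It depends only on the terms $\Psi_X$ with $X\subset B'$. These measures are therefore independent, and in law they are reflected copies of the one in $B$. In particular, $\E\langle u_x\rangle=\bar u_{\Pi x}$ for a deterministic profile $\bar u$ on $B$.

Use the product of these measures as a trial state in the Gibbs variational principle for $\log Z_{\Lambda_N}$, and take expectations. There are four kinds of contributions.

The entropy and the terms internal to a tile give, for each tile,
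\[
\E\log Z_B[f_{K,w}]-\beta\langle\bar u,Kw\rangle+\frac\beta2\|w\|_K^2 .
\]
By independence, the couplings $J_{xz}$ between different tiles give
\[
\frac\beta2\sum_{B'}\ \sum_{x\in B',\,z\in\Lambda_N\setminus B'}J_{xz}\,\bar u_{\Pi x}\cdot\bar u_{\Pi z}=\Big(\frac NL\Big)^d\frac\beta2\|\bar u\|_K^2+o(N^d).
\]
The cut terms $\Psi_X$ give zero, because they are centered and independent of the trial state. The cut terms $\Phi_X$ give at least $-d\beta\|\Phi\|L^{-a}N^d$.

Dividing by $N^d$ and letting $N\to\infty$, we find
\[
p_\Psi\ge P_L[f_{K,w}]+\frac{\beta}{2L^d}\|\bar u-w\|_K^2-d\beta\|\Phi\|L^{-a}.
\]
The middle term is nonnegative by Corollary \ref{cor:psi}.
\end{proof}

We can now prove the main estimate. Set
\[
\gamma=\frac{d/2-s}{d+2},\qquad\theta=\min\{a-s,\ \gamma(1-s)\}.
\]
Condition \eqref{range} is exactly what makes $\gamma$ and $1-s$ positive.

\begin{proposition}\label{prop:IR}
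There is $C_1=C_1(d,\alpha,a)$ such that, for all $\beta>0$, $h$ and $\Psi$, every quenched state $\mu$ satisfies
\[
\mu\big(|M_L-M_\infty|^2\big)\le C_1A\,L^{-\theta}\quad\text{for all }L\ge1,\qquad A=1+\|\Phi\|+\beta\eps^2+\beta^{-1}\log q .
\]
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:linear} with
\[
K=K^L,\qquad \ell=L^{1-\gamma},\qquad B^\circ=\{x\in B:\operatorname{dist}(x,B^c)>\ell\},\qquad\varrho=L^{-d+(d+1)\gamma}.
\]
A site at distance $t$ from $B^c$ has $\sum_yK_{xy}=\sum_{z\notin B}J_{xz}\le Ct^{-s}$. A site $x\in B^\circ$ has one image in each other tile, so $K_{xx}\le C\ell^{-d-s}$. Therefore
\[
L^{-d}\Delta\le C\big(L^{-1}\ell^{1-s}+\varrho^{-1}\ell^{-d-s}\big)\le CL^{-s-\gamma(1-s)} .
\]
Since $(d+1)/2+1-s\le d+2$, the choice of $\gamma$ also gives $\varrho\le\sqrt\varrho\le L^{-s-\gamma(1-s)}$. Combining this with Lemma \ref{lem:mirror} and with $4\beta\eps\sqrt{\log q}\le2\beta^2\eps^2+2\log q$, we obtain
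\begin{equation}\label{rate}
P_L[f_K]\le p_\Psi+C\beta A\,L^{-s-\theta}.
\end{equation}

Let $\nu$ be the spectral measure of $u$ on $(-\pi,\pi]^d$, so that $\mu(u_0\cdot u_y)=\int\cos(k\cdot y)\,\nu(dk)$. Its mass is at most $1$. By \eqref{psi}, the left-hand side of Lemma \ref{lem:decouple} with $f=f_K$ equals $\frac\beta2\int\psi_L\,d\nu$. Thus \eqref{rate} gives
\[
\int\psi_L\,d\nu\le CA\,L^{-s-\theta}.
\]
By Corollary \ref{cor:psi}, the shell $c_0/(2L)<|k|\le c_0/L$ has $\nu$-measure at most $CAL^{-\theta}$. Summing over dyadic $L$, we get $\nu(0<|k|\le t)\le CAt^\theta$ for all $t>0$. Since $\theta<2$,
\[
\mu\big(|M_L-M_\infty|^2\big)=\int_{k\ne0}\Big|L^{-d}\sum_{x\in B}e^{ik\cdot x}\Big|^2d\nu\le\int_{k\neq0}\min\Big\{1,\frac{C}{L^2|k|^2}\Big\}\,d\nu\le CAL^{-\theta}.\qedhere
\]
\end{proof}

\section{Phase Transition}\label{sec:pt}

We first identify $M_\infty$ at points of differentiability, and then let the disorder tend to zero.

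\begin{lemma}\label{lem:diff}
If $p_\Psi(\beta,\cdot)$ is differentiable at $h$ with gradient $m$, then $M_\infty=m$ almost surely in every quenched state at $(\beta,h)$.
\end{lemma}

\begin{proof}
Fix $\lambda>0$ and let $f=\frac\lambda2L^d|M_L-m|^2$. Up to an additive constant, adding $f$ amounts to shifting the field by $-\lambda m$ and adding $f_K$ with $K_{xy}=\lambda\beta^{-1}L^{-d}$. Apply Lemma \ref{lem:linear} with $B^\circ=B$ and $\varrho=L^{-d/2}$. All error terms vanish as $L\to\infty$.

The function $f_{K,w}$ depends only on the mean $\bar w$ of $w$ over $B$. Writing $v=\lambda(\bar w-m)$, and recalling that the pressure converges uniformly in the field, we get
\[
\limsup_{L\to\infty}P_L[f]\le\sup_{v\in\R^n}\Big[p_\Psi(\beta,h+v)-m\cdot v-\frac{|v|^2}{2\lambda}\Big].
\]
The double sum in Lemma \ref{lem:decouple} is $O(L^{d-s})$. That lemma therefore yields
\[
\frac\lambda2\,\mu\big(|M_\infty-m|^2\big)\le\sup_v\Big[p_\Psi(\beta,h+v)-p_\Psi(\beta,h)-m\cdot v-\frac{|v|^2}{2\lambda}\Big].
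\]
The pressure is $1$-Lipschitz in the field, so only $|v|\le4\lambda$ matters. By differentiability, the right-hand side is $o(\lambda)$. Let $\lambda\to0$.
\end{proof}

\begin{definition}
An equilibrium state $\mu$ of the clean model at $\beta_0$ is \emph{homogeneous} if
\begin{equation}\label{homog}
\mu\big(|M_L-m(\mu)|^2\big)\le C_1\big(1+\|\Phi\|+\beta_0^{-1}\log q\big)L^{-\theta}\quad\text{for all }L\ge1.
\end{equation}
\end{definition}

Almost all ergodic components of a homogeneous state have the same magnetization. Under the hypothesis of Theorem \ref{thm:main}, (F2) then shows that every homogeneous state is a pure phase.

\begin{proposition}\label{prop:limit}
Let $\Psi^j$ be disorders with strengths $\eps_j\to0$ and pressures $p_j$, and let $(\beta_j,h_j)\to(\beta_0,0)$ with $\beta_0>0$.
\begin{enumerate}
\item[(i)] If $m^j$ is an extreme point of the subdifferential of $p_j(\beta_j,\cdot)$ at $h_j$, then a subsequence of $m^j$ converges to $m(\mu)$ for some homogeneous state $\mu$ at $\beta_0$.
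\item[(ii)] If $p_j(\cdot,0)$ is differentiable at $\beta_j$, then a subsequence of $\partial_\beta p_j(\beta_j,0)$ converges to $-e(\mu)$ for some homogeneous state $\mu$ at $\beta_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) By (F3), after moving $h_j$ and $m^j$ by $o(1)$, we may assume that $p_j(\beta_j,\cdot)$ is differentiable at $h_j$ with gradient $m^j$. Let $\mu_j$ be a quenched state at $(\beta_j,h_j)$. By Lemma \ref{lem:diff} and Proposition \ref{prop:IR},
\[
m(\mu_j)=m^j,\qquad\mu_j\big(|M_L-m^j|^2\big)\le C_1\big(1+\|\Phi\|+\beta_j\eps_j^2+\beta_j^{-1}\log q\big)L^{-\theta}.
\]
Pass to a subsequence along which $\mu_j\to\mu$ weakly. Then $m^j\to m(\mu)$. Since $M_L$ is local, \eqref{homog} holds.

For any local $f$, Jensen's inequality and Lemma \ref{lem:remove} give
\[
\mu_j(f)\le p_0(\beta_j,h_j;f)-p_0(\beta_j,h_j)+\beta_j^2\eps_j^2/2 .
\]
The clean pressures are continuous in $(\beta,h)$. By (F1), $\mu$ is an equilibrium state.

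(ii) As points of joint differentiability of $p_j$ approach $(\beta_j,0)$, the gradients accumulate only at subgradients. Their first components therefore converge to $\partial_\beta p_j(\beta_j,0)$. So we may replace $(\beta_j,0)$ by a nearby point $(\beta_j',h_j')$ of joint differentiability, at a cost $o(1)$. Choose $\mu_j$ at that point, and a homogeneous limit $\mu$, as in (i).

By convexity, $\partial_\beta p_j(\beta'_j,h'_j)=-\lim_NN^{-d}\E\langle H_{\Lambda_N}\rangle$. By Lemma \ref{lem:remove}, this differs from $-e(\mu_j)$ by at most $\beta_j'\eps_j^2$. Finally, $e(\mu_j)\to e(\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(a) Let $\bar m$ be a point of the convex hull of the $m_i$ that is none of them. In the affinely independent case, take the barycenter. Let $h_t$ minimize
\[
h\longmapsto p_\Psi(\beta_0,h)-\bar m\cdot h+|h|^2/2 .
\]
By (F2) and \eqref{close}, $p_\Psi(\beta_0,h)-\bar m\cdot h\ge p_0(\beta_0,0)$ for all $h$. Comparing with $h=0$ gives $|h_t|\le\beta_0\eps$. By minimality, $\bar m-h_t$ belongs to the subdifferential $D$ of $p_\Psi(\beta_0,\cdot)$ at $h_t$.

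Fix a small $\eta'\in(0,\eta)$. By Proposition \ref{prop:limit}(i), if $\eps$ is small enough, every extreme point of $D$ is within $\eta'$ of some $m_i$. The point $\bar m-h_t$ is not, so $D$ is not a singleton.

Suppose that the $m_i$ are affinely independent and that no extreme point of $D$ is within $\eta'$ of $m_i$. Then $D$ lies within $\eta'$ of the convex hull of the other $m_j$. For small $\eta'$ and $\eps$, this contradicts $\bar m-h_t\in D$.

(b) We may assume $\eta<e_j-e_i$. Let $g=p_\Psi(\cdot,0)$. By Proposition \ref{prop:limit}(ii), there is $\delta\in(0,\min\{\eta,\beta_0\})$ such that, for $\eps\le\delta$ and $|\beta-\beta_0|\le\delta$, the derivative $g'(\beta)$ is within $\eta/2$ of $\{-e_1,\dots,-e_r\}$ whenever it exists. In particular, it avoids the interval
\[
(-e_j+\eta/2,\ -e_i-\eta/2).
\]
By (F2) and \eqref{close},
\[
\frac{g(\beta_0)-g(\beta_0-\delta)}{\delta}\le-e_j+\frac{\beta_0^2\eps^2}{2\delta},\qquad
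\frac{g(\beta_0+\delta)-g(\beta_0)}{\delta}\ge-e_i-\frac{\beta_0^2\eps^2}{2\delta}.
\]
For small $\eps$, the derivative thus takes values on both sides of that interval. Being monotone, it jumps over it.
\end{proof}

\begin{remark}
Finiteness of the set of pure phases is not essential. The proof of non-differentiability in (a) works whenever the closure of the set of their magnetizations is not convex. The proof of (b) needs only a gap in the energies of homogeneous states. This is how we treat the Potts model, whose pure phases we do not classify.
\end{remark}

\section{Applications: random bonds, random fields and quantum spins}\label{sec:app}

\subsection{Random bonds}

The model \eqref{potts} has the form \eqref{ham} with $\Phi=0$, and with $\phi$ mapping the $q$ colors to the standard basis of $\R^q$. Put
\[
I=[\hat J^{-1}\log q,\ 4\hat J^{-1}\log q],\qquad T(\beta)=\max\{\log q,\ \beta\hat J/2\}.
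\]
Call a cube \emph{mixed} if its spins are neither all equal nor all distinct. As in \cite{KS}, large $q$ forces a local choice between energy and entropy. Here we obtain this from the variational principle.

\begin{lemma}\label{lem:largeq}
Fix $L$. As $q\to\infty$, we have $p_0(\beta,0)/T(\beta)\to1$ and $\mu(\Lambda_L\text{ is mixed})\to0$, uniformly in $\beta>0$ and in the equilibrium state $\mu$ at $\beta$.
\end{lemma}

\begin{proof}
Let $\prec$ be the lexicographic order. For $R\ge L$, let $V_R=\{y\prec0:|y|_\infty\le R\}$, and let $\mathcal N$ be the event that $\sigma_0\ne\sigma_y$ for all $y\in V_R$. Set
\[
Y=\frac2{\hat J}\sum_{y\prec0}J_{0y}\ind_{\sigma_y=\sigma_0}\in[0,1],\qquad \tau_R=\frac1{\hat J}\sum_{|y|_\infty>R}J_{0y}.
\]
Then $-e(\mu)=\frac12\hat J\mu(Y)$, and $Y\le\tau_R$ on $\mathcal N$.

The entropy density is at most the conditional entropy of $\sigma_0$ given the spins in $V_R$. Off $\mathcal N$, the spin $\sigma_0$ equals one of those spins. Hence $\mathcal S(\mu)\le\mu(\mathcal N)\log q+\log(2|V_R|)$. Testing (F1) with the uniform product measure and with a constant configuration gives $p_0\ge T$. Altogether,
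\begin{align*}
T\le p_0&\le T\big[\mu(\mathcal N)+\mu(Y)\big]+\log(2|V_R|)\\
&\le T\big[1+\tau_R-\mu\big((1-Y)\ind_{\mathcal N^c}\big)\big]+\log(2|V_R|).
\end{align*}
Letting $q\to\infty$ and then $R\to\infty$ proves the first claim.

Let $\mathcal A$ be the event that $\sigma_y=\sigma_0\ne\sigma_z$ for some $y,z\in V_L$. On $\mathcal A$, the event $\mathcal N$ fails and $1-Y\ge cL^{-\alpha}$. Thus
\[
cL^{-\alpha}\mu(\mathcal A)\le\tau_R+\frac{\log(2|V_R|)}{\log q},
\]
and so $\mu(\mathcal A)\to0$. The same holds for the event $\mathcal A'$ defined with the reversed order.

Suppose that neither $\mathcal A$ nor $\mathcal A'$ occurs at any site of $\Lambda_L$, and that two sites $x\prec y$ of $\Lambda_L$ share a color. Then every $z\prec y$ and every $z\succ x$ in $\Lambda_L$ has that color. So $\Lambda_L$ is not mixed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:potts}]
We may assume that $\eta$ is small. Let $\mu$ be a homogeneous state at some $\beta_0\in I$. The right-hand side of \eqref{homog} is at most $C_1(1+\hat J)L^{-\theta}$, which does not depend on $q$.

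Take $L\ge4$. If the spins in $\Lambda_L$ are all equal, then $|M_L|=1$. If they are all distinct, then $|M_L|=L^{-d/2}\le1/2$. At least one of these two values differs from $|m(\mu)|$ by $1/4$ or more. By Chebyshev's inequality, the corresponding event has probability at most $16C_1(1+\hat J)L^{-\theta}$.

Choose $L$ large, and then $q$ large. By Lemma \ref{lem:largeq}, the other event has probability as close to $1$ as we wish. So the probabilities $\mu(\sigma_0=\sigma_y)$, $0<|y|_\infty<L$, are either all close to $0$ or all close to $1$. Since $J$ is summable, for $q\ge q_0$ every homogeneous state at every $\beta_0\in I$ satisfies
\[
-e(\mu)\le\eta/4\qquad\text{or}\qquad-e(\mu)\ge\hat J/2-\eta/4 .
\]

Fix such a $q$ and let $g=p_\Psi(\cdot,0)$. By Proposition \ref{prop:limit}(ii) and the compactness of $I$, for small $\eps$ the derivative $g'$ avoids $(\eta/2,\ \hat J/2-\eta/2)$ on $I$. The mean slope of $T$ over $I$ is $\hat J/3$. By Lemma \ref{lem:largeq} and \eqref{close}, the mean slope of $g$ over $I$ is close to $\hat J/3$ if $q_0$ is large and $\eps$ is small. Hence $g'$ takes values on both sides of the forbidden interval, and jumps over it.
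\end{proof}

\subsection{Random fields}

\begin{proof}[Proof of Corollary \ref{cor:ising}]
Raoufi \cite[Theorem 1]{Ra} proved that, for summable, irreducible, translation-invariant ferromagnetic couplings, every translation-invariant Gibbs measure of the Ising model is a convex combination of the plus and minus states. For $\beta>\beta_c$ there are thus exactly two pure phases, with magnetizations $\pm m^*(\beta)\neq0$. Theorem \ref{thm:main}(a) gives the jump.

If the fields are symmetric, then $p_\Psi(\beta,\cdot)$ is even and has a minimum at $0$. For $\eta<m^*(\beta)$, the point $h_t$ is its only minimizer, so $h_t=0$.
\end{proof}

For the Gaussian couplings mentioned after the corollary, choose $a\in(s,1]$ with $a<2b-d$. The strength is then finite.

\subsection{Quantum spins}

Now each site carries the space $\mathbb C^q$. The components $\phi^1,\dots,\phi^n$ are Hermitian matrices with $\sum_i\|\phi^i\|^2\le1$, and $u^i_x$ is the copy of $\phi^i$ at $x$. The terms $\Phi_X$ and $\Psi_X$ are Hermitian operators on the sites of $X$, measured in operator norm. The group $\mathbb G$ permutes the sites. Partition functions are traces, and pure phases are the extremal translation-invariant equilibrium states.

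\begin{proof}[Proof of Theorem \ref{thm:quantum}]
The map $G\mapsto\log\Tr e^G$ is convex and $1$-Lipschitz in operator norm, and its second derivative in the direction $D$ is at most $\|D\|^2$. Convexity replaces Jensen's inequality. The Gibbs variational principle, the equivalence of equilibrium and tangent states, and (F2) hold as before \cite{Is}.

For fixed $i$, the operators $u^i_x$ commute. So $M_\infty$ and the spectral measure $\nu$ can be defined one component at a time. In a homogeneous state, the variance of the magnetization over the ergodic decomposition is at most $\mu(|M_L-m(\mu)|^2)$ for every $L$, hence zero.

The only step that needs a new argument is Lemma \ref{lem:linear}. We show that it holds for $\varrho\le1/n$, with $\log q$ replaced by $n\log q$ and with an extra error $C'\varrho$. Here $C'$ is bounded in terms of $n,\beta,|h|,\hat J,\|\Phi\|$ and the largest row sum of $K$.

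Give the sites of $B^\circ$ independent labels. Each label $i\in\{1,\dots,n\}$ has probability $\varrho$, and otherwise the site is unlabeled. Let $\xi^i_x$ indicate that $x$ has label $i$, and put $\hat u^i_x=\xi^i_xu^i_x/\varrho$. All the $\hat u^i_x$ commute, since at most one is nonzero at each site. Let $E_w$, $w\in W_\xi$, be their joint spectral projections. There are at most $q^{|\xi|}$ of them, where $|\xi|$ is the number of labeled sites, and $\E_\xi|\xi|\le n\varrho L^d$.

The bound $\E_\xi\|u-\hat u\|_K^2\le\Delta$ holds as an operator inequality, by the same computation for each component. Let $G$ be the exponent of $Z_B[f_K-\frac\beta2\|u-\hat u\|_K^2]$, and let $G_w$ be that of $Z_B[f_{K,w}]$. Then $E_wGE_w=E_wG_wE_w$. Put $\mathcal P(G)=\sum_wE_wGE_w$. By Peierls' trace inequality,
\[
\Tr e^{G}\le e^{\|G-\mathcal P(G)\|}\,\Tr e^{\mathcal P(G)}\le e^{\|G-\mathcal P(G)\|}\sum_{w\in W_\xi}\Tr e^{G_w}.
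\]

The map $\mathcal P$ is a contraction. It fixes the operators supported on unlabeled sites, and it fixes $\|\hat u\|_K^2$. It also fixes $u^i_x\hat u^i_y$ unless $x$ is labeled and $x\ne y$, in which case the labels of $x$ and $y$ are independent. Summing the norms of the remaining terms, we obtain
\[
\E\,\E_\xi\|G-\mathcal P(G)\|\le2n\varrho L^d\Big[\beta\Big(\hat J+\|\Phi\|+\sum_{X\ni0}\E\|\Psi_X\|+\max_x\sum_yK_{xy}\Big)+|h|\Big].
\]
The proof of Lemma \ref{lem:linear} now concludes as before.

In both applications of that lemma, $K$ has bounded row sums, $\varrho\le1/n$ for large $L$, and the extra error is no larger than the errors already present, up to a constant. So Proposition \ref{prop:IR} holds with a constant that is uniform for $(\beta,h)$ near $(\beta_0,0)$ and $\eps\le1$. With this constant in \eqref{homog}, Section \ref{sec:pt} applies unchanged.
\end{proof}

\section{Concluding Remarks}\label{sec:end}

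The two restrictions in \eqref{range} enter at different places. The bound $\alpha<3d/2$ makes the fluctuations of the disorder in Lemma \ref{lem:linear} smaller than the cost of a droplet, and it cannot be removed for $d=1$. The bound $\alpha<d+1$ makes the surface of a block negligible, and it is a limit of the method.

In particular, we do not treat $d=2$, $\alpha=3$. There a droplet costs $L\log L$, and the symmetric Ising case is known to order \cite{DHM}. We expect Theorem \ref{thm:main} to hold at this exponent, but our error terms are no longer summable over the scales. For the same reason we say nothing about $\alpha\ge d+1$ in $d\ge3$.

Proposition \ref{prop:IR} holds for disorder of any strength. Smallness was used only to compare with the clean model, so the estimate may help in locating the strength at which the latent heat disappears. It would also be useful to dispense with reflection invariance in Lemma \ref{lem:mirror}, and to extend Theorem \ref{thm:quantum} to ground states.

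\end{document}
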